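# Every 3-Manifold is a Summand of a Real Projective Manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every closed 3-manifold $Y$ there is a closed 3-manifold $N$ such that $Y\#N$ admits a real projective structure. These are the first known nontrivial connected sums with such a structure.

## 1. Introduction

A *real projective structure* on a 3-manifold is an atlas of charts into $\mathbb{RP}^3$ whose coordinate changes are locally projective. Such structures are plentiful. Every manifold with a Thurston geometry has one after passing to a double cover [Mo], and hyperbolic pieces can sometimes be glued projectively along tori [BDL].

Cooper and Goldman [CG] proved that $\mathbb{RP}^3\#\mathbb{RP}^3$ has no real projective structure. Their theorem is related to Benoist's classification [Be]. It was extended to higher dimensions by Çoban [Ço] and Choi [Ch2], and Ruffoni [Ru] found further examples in dimensions at least five. In dimension three no other example seems to be known.

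Cooper and Goldman asked whether any connected sum is projective. The natural strengthening of their theorem would say that closed projective 3-manifolds are prime, and there is evidence for this in the affine case. Choi [Ch1] showed that a closed affine 3-manifold is prime unless it contains a certain kind of solid torus or solid Klein bottle, called a toral $\pi$-submanifold. Choi and Wu showed that it is prime if it is covered by a domain in $\mathbb R^3$; see [Ch1].

We show that the strengthening is false, and that there is no restriction at all on the summands.

**Main Theorem.** *For every closed connected 3-manifold $Y$ there is a closed 3-manifold $N$ such that $Y\#N$ admits a real projective structure. If $Y$ is orientable, then $N$ can be taken orientable.*

In particular, projective 3-manifolds can have arbitrarily many prime summands, and $\mathbb{RP}^3\#\mathbb{RP}^3\#N$ is projective for some $N$. By [CG], the summand $N$ cannot be omitted in general. The statement parallels Kapovich's theorem [Kap] that every closed spin 4-manifold is a summand of a conformally flat one.

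To give some intuition, suppose that an essential sphere is to be held in place by straight wires on both sides. Sweep it out by a closed curve with four bends, each held by wires. In the middle of the sweep we would like each bend to flip to the opposite side. The old and new positions of a bend together form a loop around the wires, so the flip needs a disc that spans this loop and misses the wires. A Hopf manifold $(\mathbb R^3\setminus 0)/\langle\gamma\rangle$ supplies such a disc, which passes behind the origin. This is how the solid tori singled out by Choi enter. Section 3 carries out this construction, and Section 2 shows how to complete it to a closed manifold.

The proof gives no control over $N$, and it produces no new manifold without a projective structure. We do not know whether $N$ can be a connected sum of copies of $S^2\times S^1$. The primeness of closed affine 3-manifolds is also left open.

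## 2. A closing principle

We use the model $S^3=(\mathbb R^4\setminus0)/\mathbb R_+$ with the group $\mathsf{SL}^\pm(4,\mathbb R)$. A *segment* is an arc that develops into a great circle. A compact projective manifold with boundary is always regarded as lying in a slightly larger open one $U$, which carries an auxiliary Riemannian metric.

A continuous function $f$ is *2-convex* at a point if there are $c,\rho>0$ such that each nearby point $p$ is the midpoint of a segment of length $2\rho$ along which
$$f(q)\ge f(p)+c\,d(p,q)^2 .$$
The name follows Carrière's notion of 2-convexity [Ca]. The following functions are 2-convex:

1. A smooth function with nonzero differential which has a nondegenerate local minimum along some line through the point.
2. The maximum of finitely many 2-convex functions.
3. The minimum of two smooth functions whose level surfaces are strictly convex. Here one uses a line tangent to both level surfaces.

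Tubes about a great circle have saddle boundary. So near the circle, and off it, both the distance to the circle and its negative are of type (1).

A compact set $K\subset U$ is *strictly 2-convex* if $K=\{f\le0\}$ for a continuous function $f$ that is 2-convex at each of its zeros. A *chord* of $K$ is an embedded segment with both endpoints outside $K$.

**Theorem 2.1.** *Suppose that $K$ is strictly 2-convex and that each of its points lies on a chord. Then a neighborhood of $K$ embeds projectively in a closed projective 3-manifold.*

The proof uses a form of grafting. Given two disjoint compact surfaces with projectively isomorphic neighborhoods, we may cut along both and reglue crosswise. We call this an *exchange*. It creates a singular curve along the boundary of the surfaces. Near that curve the structure is a double branched cover of a nonsingular one, and we say that the cone angle is $4\pi$.

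Suppose that the singular set of a closed manifold $X$ is a link of geodesic polygons with cone angle $4\pi$. Call a corner $v$ *good* if it has a compact connected neighborhood $T_v$ which projectively covers a thin tube about a great circle $\ell_v$, branched only along the two edges at $v$. We require that $\ell_v$ pass through the image of $v$ and not be coplanar with these two edges.

**Lemma 2.2.** *A neighborhood of $K$ embeds in the nonsingular part of such an $X$, with all corners good. The sets $T_v$ are disjoint from $K$ and from each other.*

*Proof.* Write $K=\{f\le 0\}$. Chords can be perturbed. So there is a compact family of chords, two of which pass through each point of $K$ at an angle bounded below. They have embedded neighborhoods of a definite size, and their endpoints are a definite distance from $K$. Choose $\rho$ small compared with these quantities and with the size of convex charts, and small enough for the 2-convexity of $f$.

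Next choose $r\ll\rho$. Take chords $\ell_1,\dots,\ell_m$ from the family so that each point of $K$ is within $r/2$ of two of them which make a definite angle there. We measure distance from $\ell_i$ in the round metric obtained by developing $\ell_i$. Near $K$ put
$$h_i=\min\big(\operatorname{dist}(\cdot,\ell_i)-r,\ r\big).$$
For sufficiently small $\delta>0$ we have:

> $(*)$ Let $g$ be one of the functions $f,\pm h_i$. If $f(p)<\delta$ and $0<g(p)<\delta$, then $p$ is the midpoint of a segment of length $2\rho$ on which $g\ge g(p)$, with $g>\delta$ outside its middle half.

For $h_i$, use the tangent line to a meridian of the tube about $\ell_i$. For $-h_i$, use the line perpendicular to the meridian disc. At round distance $s$ along that line, the sine of the distance to $\ell_i$ is multiplied by $\cos s$.

Fix $0<\epsilon_0<\dots<\epsilon_m<\delta$. For a sequence of signs $\alpha=(\alpha_1,\dots,\alpha_k)$ put
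$$F_\alpha=\max(f,\alpha_1h_1,\dots,\alpha_kh_k),\qquad K_\alpha=\{F_\alpha\le\epsilon_k\}.$$
By downward induction on $k$ we construct a closed singular manifold $X_\alpha$ with the following properties.

- It is obtained by exchanges from finitely many copies $S_j$ of $S^3$. Each $S_j$ contains a convex ball $U_j$ identified with a ball of diameter less than $\rho/4$ in $U$. These identifications define a projection to $U$ on part of $X_\alpha$.
- Each exchange is made along two lifts of a surface in $\{F_\alpha<\delta\}$ with polygonal boundary.
- The projection has a section $s_\alpha$ over a neighborhood of $K_\alpha$, with nonsingular image.
- All corners are good, and the $T_v$ are disjoint from each other and from $s_\alpha(K_\alpha)$.

The case $k=0$ is the lemma.

If $k=m$, each component of $K_\alpha$ lies in two thin transverse tubes, so it has diameter $O(r)$. Partition $K_\alpha$ into finitely many small compact pieces, and use one sphere for each piece.

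Let $k<m$, and write $\alpha\pm$ for the two extensions of $\alpha$. Choose a compact surface
$$\Pi\subset\{h_{k+1}=0\}\cap\{F_\alpha<\epsilon_{k+1}\}$$
whose interior contains $K_\alpha\cap\{h_{k+1}=0\}$. Move it slightly near its boundary so that the boundary is a generic polygonal link with short edges. The surface $\Pi$ lies in the interiors of both $K_{\alpha+}$ and $K_{\alpha-}$.

Form $X_\alpha$ from $X_{\alpha+}\sqcup X_{\alpha-}$ by an exchange along $s_{\alpha+}(\Pi)$ and $s_{\alpha-}(\Pi)$. The section $s_{\alpha+}$ on $\{h_{k+1}\le0\}$ and the section $s_{\alpha-}$ on $\{h_{k+1}\ge0\}$ now join to give $s_\alpha$. The old sets $T_v$ are undisturbed.

Let $p$ be a corner of $\partial\Pi$. Then $\epsilon_k<F_\alpha(p)<\delta$. Apply $(*)$ to a function $g$ that realizes $F_\alpha(p)$. We get a segment $I$ through $p$ which misses $K_\alpha$, and which meets the exchange surfaces only in its middle half. These conditions are open, so we may take the direction of $I$ generic. Then $I$ is not coplanar with the two edges at $p$, and it meets the projection of the singular set only at $p$.

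In each $S_j$ for which $U_j$ meets the middle half of $I$, take a thin tube about the great circle extending $I\cap U_j$. This circle meets $U_j$ only over $I$, because $U_j$ is small and convex. Hence every cut that meets one of these tubes is reglued within their union.

The developing map along $I$ identifies all these tubes with a single tube. So in $X_\alpha$ they form a cover of that tube, branched only along the two edges at the new corner. This cover misses $s_\alpha(K_\alpha)$, since $I$ misses $K_\alpha$. By genericity, the great circles belonging to different corners are disjoint in each $S_j$. After thinning the tubes, the last property holds. $\square$

Next we remove the corners. The method is a version of Davis's reflection trick [Da], with reflections in points.

**Lemma 2.3.** *A neighborhood of $K$ embeds in the nonsingular part of a closed manifold whose singular set is a link of closed geodesics with cone angle $4\pi$ and trivial holonomy.*

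*Proof.* Let $X$ be as in Lemma 2.2, and let $v$ be a corner with neighbors $v',v''$. In a chart containing the two edges at $v$, choose a plane through $v'$ and $v''$ that misses $v$. Let $\iota_v$ be the linear involution that fixes the vector $v$ and is $-1$ on the corresponding hyperplane of $\mathbb R^4$. It reverses every line through $v$. If $v,v'$ are adjacent, then $\iota_v$ and $\iota_{v'}$ are simultaneously diagonalizable, so
$$(\iota_v\iota_{v'})^2=1. \tag{2.1}$$

Choose a plane containing $\ell_v$ which has both edges at $v$ on the same side. Let $Q_0$ be a narrow band on a Clifford torus, with core $\ell_v$, bounded by two great circles, and tangent to this plane at $v$. Put $Q_1=\iota_vQ_0$. It has the same tangent plane at $v$.

The preimage $\widetilde Q_i$ of $Q_i$ in $T_v$ is an unbranched cover of $Q_i$, two of whose sheets touch at $v$. Both covers are determined by the same cover $\tilde\ell\to\ell_v$, with two marked points over $v$. To see this, push $\ell_v$ off $v$, away from the edges.

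The reflection $\iota_v|\ell_v$ lifts to $\tilde\ell$ so as to preserve the marked pair. If the marked points lie on different circles, reflect each circle about its marked point. If they lie on the same circle, take the lift that swaps them. Thus $\iota_v$ lifts to an isomorphism $\widetilde Q_0\to\widetilde Q_1$ respecting the point of contact.

Take copies $X_g$ of $X$ indexed by $g\in(\mathbb Z/2)^{\{\text{corners}\}}$, and let $e_v$ denote the basis vectors of this group. For each $v$ and each $g$ with $g_v=0$, make an exchange by $\iota_v$ along $\widetilde Q_0\subset X_g$ and $\widetilde Q_1\subset X_{g+e_v}$. The boundaries of the bands become singular closed geodesics with trivial holonomy.

At $v$, the two sides that contain no edges are joined without singularities. The two sides that contain edges are joined so that each edge continues straight on as its reflected copy. There we see the double cover of a ball branched over two crossing segments.

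Each edge of $X$ now closes up after passing through four copies, and its holonomy is trivial by (2.1). The two geodesics at a crossing are distinct, since they come from different edges of $X$.

Near its singular graph, our space is a double branched cover of a projective manifold. In that manifold, a closed geodesic with trivial holonomy can be moved to follow any nearby great circle. Generic small moves make these geodesics disjoint. Modify the double cover along the annuli swept out by the moves. The result is branched over the new link and is unchanged elsewhere. $\square$

It remains to replace tubes about these geodesics by nonsingular pieces. Gluing along boundaries of tubes about lines is familiar from Kato's construction of complex threefolds [Kat]; compare also [CG, §3].

Let $T=\{|z_1|=|z_2|\}\subset S^3\subset\mathbb C^2$, with $\pi_1T=\mathbb Z^2$ generated by a meridian $\mu$ and a longitude $\lambda$ of $\{z_2=0\}$. For a finite-index subgroup $L\subset\mathbb Z^2$, say that a boundary torus has *type $L$* if it has a collar isomorphic to the $L$-cover of a collar of $T$ in $\{|z_2|\ge|z_1|\}$. The map $(z_1,z_2)\mapsto(z_2,z_1)$ swaps the two sides of $T$. So a torus of type $L$ can be glued to one of type $L^*$, where $*$ interchanges $\mu$ and $\lambda$.

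**Lemma 2.4.** *For each $L$ there is a compact projective manifold whose boundary is nonempty and consists of tori of type $L$.*

*Proof.* Let $a,b$ be the images of $\mu,\lambda$ in $A=\mathbb Z^2/L$. Let $k$ be the order of $a$, and put $c=a+b$. Remove from $S^3$ thin tubes about $k+2$ Hopf fibers. Each longitude is homologous to the sum of the other meridians.

Send the meridians to $a,\dots,a,c,0\in A$. Then the longitudes go to $b,\dots,b,0,c$. In the resulting $A$-cover, each of the first $k$ boundary tori is covered by one torus of type $L$. The last two are covered by equally many tori, of types $\langle n\mu,\lambda\rangle$ and $\langle\mu,n\lambda\rangle$ respectively, where $n$ is the order of $c$. Glue these in pairs. $\square$

*Proof of Theorem 2.1.* Remove thin tubes about the singular geodesics in Lemma 2.3. Round tubes of all radii are projectively equivalent, so each boundary torus has some type $L$. Take enough copies of this manifold that all their boundary tori can be matched with those of the manifolds given by Lemma 2.4 for the types $L^*$. $\square$

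We shall apply the theorem to polyhedra. An edge is *reflex* if its interior dihedral angle exceeds $\pi$.

**Lemma 2.5.** *Let $V$ be a compact projective manifold, each of whose boundary components is of one of two kinds:*

- *smooth, with a defining function of type (1);*
- *polyhedral, with each face developing into an open hemisphere.*

*Suppose that the reflex edges lie on finitely many chords, called* wires, *which miss the smooth components. Remove thin tubes about the wires. Then an arbitrarily small perturbation of the faces makes the result strictly 2-convex.*

*Proof.* Away from the wires, the polyhedral boundary is locally convex. So the remaining manifold is locally an intersection of half-spaces and complements of tubes.

For each face, work in an affine chart containing its developed image. Replace its affine defining function $a$ by $a+\eta q$, where $q$ is strictly convex and $\eta>0$ is small compared with the radius of the tubes. Near each boundary point, take the maximum of the functions defining the faces and tubes present there. This function is 2-convex by (1) and (2). $\square$

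## 3. An example with a sphere crossing four Hopf manifolds

**Proposition 3.1.** *There is a manifold $V$ as in Lemma 2.5 with the following properties.*

*(a) The wires miss the interior of $V$, and every point of $V$ lies on a chord.*

*(b) The smooth boundary consists of four tori. Each has a neighborhood isomorphic to that of the splitting torus in a closed projective manifold $J\cup J'$, with $V$ on the side of $J'$.*

*(c) Let $\widehat V$ be $V$ with four copies of $J$ attached. There is a map $S^2\to\operatorname{int}\widehat V$, and a chord $\kappa$ crossing $V$ once between the interiors of two faces, such that $\kappa$ meets the sphere transversely in exactly one point.*

The construction occupies this section. On the hemisphere $\xi_1>0$ use the coordinates
$$(x,y,t)=(\xi_2,\xi_3,\xi_4)/\xi_1 ,$$
and think of $t$ as time. Let
$$R(\xi)=(-\xi_2,\xi_1,-\xi_3,\xi_4),\qquad \sigma(\xi)=(\xi_1,\xi_2,-\xi_3,-\xi_4).$$
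Fix a small $\varepsilon>0$. The sign $\approx$ denotes equality up to $O(\varepsilon)$. Put $e=\varepsilon(1+|x|)$ and
$$
\begin{aligned}
E&=\{e<y<1+t/50-|x|/2\},\\
B&=\{-e\le y\le 1-\varepsilon t-|x|/2\},\\
C&=\{|x|<1,\ |y|\le e\},\\
H&=B\setminus(E\cup C).
\end{aligned}
$$
Write $E',B',H'$ for the images of $E,B,H$ under $\sigma$.

For $-24<t<0$, a time slice of $H$ is a horseshoe. It consists of an arch over the triangle $E$ and two thin arms $|y|\le e$, which point inward and end at $x=\pm1$. The four sets $R^iH$ fit together at the ends of their arms, and the faces of the arms continue without creases. They form a ring whose arches lie alternately above and below $\xi_3=0$.

**The caps.** Let
$$W=\{\xi_3<\xi_1/2-|\xi_2|+\varepsilon\xi_4\},\qquad G=S^3\setminus\bigcup_i R^i(W\cup E).$$
The complement of the four wedges $R^iW$ is given by
$$|\xi_1|/2-|\xi_2|+\varepsilon\xi_4\ \le\ \xi_3\ \le\ |\xi_1|-|\xi_2|/2-\varepsilon\xi_4 .$$
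Thus $o=(0,0,0,-1)$ is an interior point of $G$. In our chart, the right-hand inequality defines the roof of $B$.

Away from $o$, the points of $G$ above the slab $|\xi_3|\le\varepsilon(|\xi_1|+|\xi_2|)$ lie in $H$ or $R^2H$. Those below it lie in $RH$ or $R^3H$, and those within it lie in the arms. Near $t=-10$, the set $W$ misses $H$, because the part of $W$ above the slab lies in $E$. So the ring of slices $R^i(H\cap\{t=-10\})$ is a cross-section of $G$.

Let $V^-$ be the closed piece of $G$ that this ring cuts off and that contains $o$. Both $W$ and $E$ shrink as $\xi_4$ decreases. Hence $V^-$ is star-shaped about $o$, and so contractible. Put $V^+=\sigma V^-$.

**The flip.** Define two cones
$$
\begin{aligned}
O&=\{\,|x|/2-1+t/10<y<\varepsilon|x|-(t+1)/5\,\},\\
O'&=\{\,2-2t-\varepsilon|x|<y<2t-|x|/2\,\}.
\end{aligned}
$$
The slices of $O$ shrink to the vertex $(0,-11/15,8/3)$. Those of $O'$ grow from the vertex $(0,1,1/2)$. The slices are triangles with one side slightly dented, and those of $O'$ are similar to those of $O$ turned upside down.

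For $-10\le t\le2$ put
$$P=E\cup E'\cup C\cup(O\setminus B)\cup(O'\setminus B').$$
The complement of $P$ evolves as follows.

- At $t=-10$ it is the exterior of $O$ together with the horseshoe $H$, which lies inside $O$.
- At $t\approx-6$ the descending top of $O$ reaches the apex of $B$, and the horseshoe joins the exterior. The top of $O$ passes the arms at $t\approx-1$. For $t\ge0$ the cone $O$ lies in $E'$.
- At $t=0$ we have $P=E\cup C\cup E'$. The complement is the exterior of a rhombus, with the two arms pointing into the rhombus.
- At $t=1/2$ the cone $O'$ appears inside $E$. Its bottom passes the arms at $t\approx1$, after which it contains $E$. It passes the apex of $B'$ at $t\approx3/2$.
- At $t=2$ the complement is the exterior of $O'$ together with the horseshoe $H'$, which lies inside $O'$.

**The Hopf manifold.** We now identify the final exterior with the initial one. Use the affine chart $\mathbb A=\{\omega>0\}$, where $\omega=\frac52\xi_1-\xi_4$. Put
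$$\tau=\xi_1/\omega=1/(\tfrac52-t).$$
The time slices are the parallel planes $\tau=\text{const}$, and $-10\le t\le2$ corresponds to $2/25\le\tau\le2$.

Extend $O$ and $O'$ to $\mathbb A$ by their homogeneous inequalities. There both are cones opening toward increasing $\tau$. The vertex of $O$ in $\mathbb A$ is antipodal to the one named above, and has $\tau=-6$. The vertex of $O'$ has $\tau=1/2$.

So for each $\nu>0$ there is an orientation-preserving affine map $\gamma$ of $\mathbb A$ with
$$\gamma O=O',\qquad \tau\circ\gamma=\nu(\tau+6)+\tfrac12 .$$
We may vary $\nu$ by composing with homotheties about the vertex of $O$. Take $\nu$ so large that all eigenvalues of $\gamma$ have modulus greater than $1$. Then $\gamma$ has a fixed point $p_*$, at a level $\tau_*<-6$. The quotient $(\mathbb A\setminus p_*)/\langle\gamma\rangle$ is a closed Hopf manifold.

The slab $2/25\le\tau\le\tau_1$, where $\tau_1=\nu(2/25+6)+1/2>2$, is a fundamental domain for $\gamma$ on $\{\tau>\tau_*\}$. Using a partition of unity, choose a smooth $\gamma$-invariant function on $\{\tau>\tau_*\}$ whose restriction to each slice is a strictly convex quadratic polynomial. Let $D$ be a sublevel set, so large that within the slab its interior contains all the polyhedra defined in our chart. Since the slices of $D$ are ellipses, its boundary is of type (1).

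Let $J'=D/\langle\gamma\rangle$, and let $J$ be the closure of its complement in the Hopf manifold. The boundary of a slice of $D$ is null-homotopic in $J$. Indeed, the part of $D$ below that slice is bounded. So we may enlarge the loop within its plane, lower it below the level $\tau_*$, and contract it there.

**Assembly.** Form a manifold $Z$ from three pieces:

- $D\setminus P$, for $-10\le t\le2$;
- $D\setminus O'$, for $2\le\tau\le\tau_1$;
- $H'$, for $2\le t\le10$.

Attach the last two pieces, as separate sheets, to the two components of the final slice of the first. Then use $\gamma$ to identify $D\setminus O$ at $t=-10$ with $D\setminus O'$ at $\tau=\tau_1$.

Glue the four copies $R^iZ$ along the ends of their arms. Attach $V^-$ along the ring at $t=-10$ and $V^+$ along the ring at $t=10$. The result is $V$. None of these gluings creates an edge.

*Proof of Proposition 3.1.* Statement (b) holds by construction.

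Every face of $V$ develops into an open hemisphere. The faces coming from $W$ lie in $\xi_4<0$, and those from $\sigma W$ lie in $\xi_4>0$. The remaining faces lie, up to powers of $R$, in $\xi_1>0$, in $\xi_1+\xi_2>0$, or in $\mathbb A$. Each face of $O'$ continues through the identification as a face of $\gamma O$, and ends there.

Away from the smooth boundary, $V$ is locally the complement of a union of the open polyhedra above. Intersections of their boundaries give convex edges of $V$. Reflex edges arise only from edges of the polyhedra themselves. Up to powers of $R$, the table lists them all, together with the open sets that their extensions enter at the two ends.

| Reflex edge | Earlier end enters | Later end enters |
|---|---|---|
| the edge of $W$ | $R^2W$, near $o$ | $E$, at $t\approx-25$ |
| top and two side edges of $E$ | $W$ | $O'\setminus B'$ |
| bottom and two side edges of $E'$ | $O\setminus B$ | $\sigma W$ |
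| the edge of $\sigma W$ | $E'$, at $t\approx25$ | $\sigma R^2W$ |
| top and two side edges of $O'$, continued as edges of $\gamma O$ | $E$ | $\gamma E'$ |
| two edges where the top of $O$ cuts the roof of $B$ | $O\setminus B$, at $t\approx-6$ | $E'$, at $t\approx-1$ |
| two edges where the bottom of $O'$ cuts the roof of $B'$ | $E$, at $t\approx1$ | $O'\setminus B'$, at $t\approx3/2$ |

The creases of $E$ and $E'$ along the slab at $x=0$ lie outside $V$. The dents in $O$ and $O'$ give convex edges.

The last two rows need comment. The top of $O$ passes the lower corners of $B$ at $|x|\approx2$, at a time when $E'$ has half-width $\approx2.04$. So the two edges run into $E'$, and the passage of $O$ across the base of $B$ creates no further edge. At their common earlier end, the two edges cross the plane $x=0$. Because of the term $\varepsilon|x|$, they then lie strictly below the top of $O$, and they lie strictly above the roof of $B$. The last row is checked in the same way, using that $E$ has half-width $\approx 2.04$ at $t=1$.

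Thus slight extensions of the reflex edges are wires, and they miss the interior of $V$. Lines in the $\xi_3$-direction give chords through all points. This proves (a).

For $-10\le t\le0$, draw an arc in the slice of $Z$ at time $t$. It runs from $(x,y)=(-1,0)$ outward along the arm, over the top of $E$ and just outside it, and back along the other arm to $(1,0)$. The four copies of this arc form a closed curve, and these curves sweep out an annulus in $\operatorname{int}V$. The curve at $t=-10$ is null-homotopic in $V^-$. We obtain a singular disc bounded by the curve at $t=0$.

Similarly, arcs passing beneath $E'$ for $0\le t\le10$ give a second singular disc, using $V^+$.

At $t=0$, the boundaries of these discs differ by four loops, one around each copy of $E\cup C\cup E'$. Each loop is homotopic within its slice to $\partial D$, so it is null-homotopic in $\widehat V$. The two discs and these four null-homotopies form a singular sphere. The short segment $\kappa$ crossing the arm in the $y$-direction at $x=-3/2$, $t=-8$ meets it exactly once. This proves (c). $\square$

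## 4. Proof of Main Theorem

Let $Y_0$ be $Y$ with an open ball removed. It suffices to embed $Y_0$ topologically in a closed projective manifold $M$, for then the component containing $Y_0$ is a connected sum $Y\#N$. If $Y$ is orientable, then $Y_0$ lifts to the orientation cover of $M$, which gives the last assertion.

*Outline of proof.* We realize $Y_0$ as a Euclidean polyhedron and drill along the lines of its reflex edges. This makes it strictly 2-convex, but changes its topology. At the mouth of each hole we attach a copy of $V$, whose sphere makes the meridian of the hole null-homotopic. Theorem 2.1 closes up the result, and Dehn's lemma plugs the holes.

**Lemma 4.1.** *The manifold $Y_0$ has a Euclidean structure with holonomy in $\{\pm I\}$.*

*Proof.* Let $\mathcal O$ be the orientation line bundle. Every closed 3-manifold has $w_2=w_1^2$, so $TY_0$ and $\mathcal O^{\oplus3}$ have the same $w_1$ and $w_2$. Since $Y_0$ has the homotopy type of a 2-complex, these bundles are isomorphic.

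The total space of the flat bundle $\mathcal O^{\oplus3}$ has a horizontal foliation, which is transversely Euclidean with holonomy in $\{\pm I\}$. We use the Gromov–Phillips theorem [EM]: a map from an open manifold to a foliated manifold is homotopic to one transverse to the foliation, provided it is covered by a bundle epimorphism onto the normal bundle of the foliation. Apply this to the zero section over a slightly enlarged open copy of $Y_0$, and pull back the transverse structure. $\square$

Approximate $Y_0$ by a homeomorphic polyhedron $V_0$, bounded by small triangles whose vertices are in general position. The Euclidean norm of the developing map is well defined and bounded on $V_0$. So every line leaves $V_0$ in both directions. Every line is also embedded: a self-intersection would have holonomy $-I$, and would force the line to retrace itself.

Extend each reflex edge in both directions until it leaves $V_0$. By general position, each extension either leaves at once, or runs through the interior of $V_0$ and exits transversely at an interior point of a face. These interior arcs are pairwise disjoint.

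At each such exit point $p$, place a separate copy of $V$. Use a projective map to make $\kappa$ continue the wire, and to make one of the faces crossed by $\kappa$ lie against the face of $V_0$, with the two manifolds on opposite sides.

**Lemma 4.2.** *After drilling thin tubes about all the wires, including the segments $\kappa$, and perturbing the faces slightly, these pieces can be joined near the points $p$ to form a set $K$ satisfying the hypotheses of Theorem 2.1.*

*Proof.* Perturb the faces as in Lemma 2.5. Near $p$, choose coordinates in which the two faces lie in $z=0$. To first order in $\eta$, the perturbed pieces are
$$z\le-\eta q_0\qquad\text{and}\qquad z\ge\eta q_1 ,$$
where $q_0$ and $q_1$ are strictly convex near $p$.

By adding an affine function to $q_1$, arrange that $q_0+q_1$ has a small negative minimum at $p$. The two pieces then overlap in a small lens around $p$. Identify them along this lens. Choose the tubes much thinner than the lenses, and then take $\eta$ small.

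Near the rim of a lens, the union is defined by a function of type (3). Elsewhere Lemma 2.5 applies. So $K$ is strictly 2-convex.

A point close to a wire lies on a chord close to that wire. Every other point lies on a chord of $V_0$ or of $V$ that misses the points $p$. By compactness, these chords miss the lenses once the lenses are small enough. $\square$

By Theorem 2.1, a neighborhood of $K$ embeds in a closed projective manifold. Cut this manifold along the smooth boundary tori of the copies of $V$. At each torus, attach $J$ to the side containing $K$, and attach $J'$ to the other side. By Proposition 3.1(b), the result is a closed projective manifold $M$.

Let $Y_1\cong Y_0$ be $V_0$ with a collar removed, chosen so that each interior arc meets $Y_1$ in a single subarc. Let $Y_2$ be $Y_1$ with the tubes about these subarcs drilled out. If the tubes and perturbations are small enough, then $Y_2\subset K$. Moreover, each singular sphere of Proposition 3.1(c) lies in $M$, except for the small disc removed by the tube about $\kappa$.

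Consider a meridian of one of the holes in $Y_2$. It slides along the tube, out through the collar and the lens, to a meridian of $\kappa$. There it bounds the punctured singular sphere. So it is null-homotopic outside the interior of $Y_2$. The null-homotopies for different holes lie in disjoint regions, because they use different copies of $V$.

By Dehn's lemma, the meridians bound disjoint embedded discs in $M\setminus\operatorname{int}Y_2$. Attach thickenings of these discs to $Y_2$. This plugs each hole and gives a submanifold of $M$ homeomorphic to $Y_0$. The theorem follows. $\blacksquare$

## References

[BDL] S. Ballas, J. Danciger and G.-S. Lee, *Convex projective structures on nonhyperbolic three-manifolds*, Geom. Topol. 22 (2018), 1593–1646.

[Be] Y. Benoist, *Tores affines*, Contemp. Math. 262 (2000), 1–37.

[Ca] Y. Carrière, *Autour de la conjecture de L. Markus sur les variétés affines*, Invent. Math. 95 (1989), 615–628.

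[Ch1] S. Choi, *Convex and concave decompositions of affine 3-manifolds*, Bull. Braz. Math. Soc.; arXiv:1411.1273.

[Ch2] S. Choi, *$\mathbb{RP}^n\#\mathbb{RP}^n$ and some others admit no real projective structure*, arXiv:2209.02924.

[Ço] H. Çoban, *Smooth manifolds with infinite fundamental group admitting no real projective structure*, arXiv:1811.09137.

[CG] D. Cooper and W. Goldman, *A 3-manifold with no real projective structure*, arXiv:1207.2007.

[Da] M. Davis, *Groups generated by reflections and aspherical manifolds not covered by Euclidean space*, Ann. of Math. 117 (1983), 293–324.

[EM] Y. Eliashberg and N. Mishachev, *Introduction to the h-Principle*, Amer. Math. Soc., 2002.

[Kap] M. Kapovich, *Conformally flat metrics on 4-manifolds*, J. Differential Geom. 66 (2004), 289–301.

[Kat] Ma. Kato, *On compact complex 3-folds with lines*, Japan. J. Math. 11 (1985), 1–58.

[Mo] E. Molnár, *The projective interpretation of the eight 3-dimensional homogeneous geometries*, Beiträge Algebra Geom. 38 (1997), 261–288.

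[Ru] L. Ruffoni, *Manifolds without real projective or flat conformal structures*, arXiv:2206.07206.
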